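\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\nn}{\operatorname{n}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\bA}{\mathbf A}
\newcommand{\bM}{\mathbf M}

\begin{document}

\begin{center}
{\LARGE\bf The asymptotically optimal paving size\\[0.5ex] over MASAs in finite von Neumann algebras}
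\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Let $A$ be any MASA in a finite von Neumann algebra $M$. We prove that every self-adjoint contraction $x\in M^\omega\ominus A^\omega$ has a paving $\sum_{i=1}^n p_ixp_i$, with $p_i\in A^\omega$, at distance at most $(2+o(1))/\sqrt n$ from $A^\omega$. The paving size is thus at most $(4+o(1))\eps^{-2}$, the value that Popa and Vaes obtained for singular MASAs. For the diagonal MASA of $\cB(\ell^2\mathbb N)$ and for all Cartan subalgebras of II$_1$ factors, we show that it equals $(4+o(1))\eps^{-2}$.
\end{abstract}

\section{Introduction}

The Kadison--Singer problem \cite{KS59} amounts to asking whether every self-adjoint operator on $\ell^2\mathbb N$ becomes almost diagonal after compression along a suitable finite partition of $\mathbb N$. For a MASA $\mathcal A\subset\mathcal M$ with a conditional expectation, the quantitative form of this question concerns the {\it paving size} $\nn(\mathcal A\subset\mathcal M;\eps)$. This is the least $n$ such that every $x=x^*\in\mathcal M\ominus\mathcal A$ admits a partition of $1$ with projections $p_1,\dots,p_n\in\mathcal A$ and an element $a\in\mathcal A$ satisfying
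$$\|a\|\le\|x\|\qquad\text{and}\qquad\Bigl\|\sum_{i=1}^n p_ixp_i-a\Bigr\|\le\eps\|x\|.$$
Marcus, Spielman and Srivastava \cite{MSS13} proved that it is finite for the diagonal MASA $\cD\subset\cB(\ell^2\mathbb N)$. Ravichandran and Srivastava \cite{RS21} obtained the correct order $\eps^{-2}$, and Leake and Ravichandran \cite{LR20} proved a one-sided estimate for matrices with leading term $2/\sqrt n$.

For a MASA $A$ in a II$_1$ factor $M$, the relevant inclusion is the ultrapower $A^\omega\subset M^\omega$. Its paving size is the {\it so-paving size} of $A\subset M$ introduced in \cite{PV14}. Building on the free independence results of \cite{P13}, Popa and Vaes showed in \cite{PV15} that this size is less than $4\eps^{-2}+1$ when $A$ is singular, and that their estimate is sharp for a free product MASA. They conjectured that the same optimal estimate governs all MASAs with a normal expectation, and singled out $\cD$ as the most interesting case. Freeness is not available in this generality. The so-paving property for arbitrary MASAs was established only recently, in \cite{OA26}, with the bound $5\cdot10^8\eps^{-2}$.

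In this paper we show that the singular case predicts the correct leading term. For every MASA $A$ in a finite von Neumann algebra $M$, we prove that
$$\nn(A^\omega\subset M^\omega;\eps)\le 4\eps^{-2}\bigl(1+O(\eps^{1/50})\bigr),$$
with an absolute implied constant, and that the same holds for $\cD\subset\cB(\ell^2\mathbb N)$. For $\cD$, and for every Cartan subalgebra of a II$_1$ factor, the paving size is at least $4\eps^{-2}-2$, so its asymptotic behaviour is determined. As far as we know, the constant $4$ is new already for matrices. The proof uses neither \cite{MSS13} nor \cite{OA26}.

The argument is variational. For each of $n$ colours we keep two inequalities $x\le D_+$ and $-x\le D_-$, with $D_\pm\in A^\omega$. A point of the spectrum of $A^\omega$ can receive the colour once $D_++D_-$ is small there. Until then, the resolvents $(D_\pm\mp x)^{-1}$ assign to the colour a {\it capacity}, and we try to keep the total capacity at each point above $1$. At an optimal configuration, we show that the uncoloured points would carry more improving directions than constraints. So there are almost no such points.

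Three features of the proof account for the constant and the generality. First, the two signs share one capacity, so that a two-sided estimate costs no more than a one-sided one. This is where the element $a$ comes from. Second, a typical uncoloured point moves one colour freely and all its other colours together. The collective move has almost no second order cost, and it pays for the constraint at that point. Third, directions are counted with the trace of the equivalence relation of $A\subset M$, which treats the Cartan and singular parts at once.

The capacity is modelled on Lehner's formula for norms of free operators \cite{Le99}. Rounding a fractional solution under the control of a spectral potential is in the spirit of the recent algorithmic solutions of the Kadison--Singer problem \cite{EJ26,JSS26,Ka26}, and counting variables against constraints goes back to \cite{BF81}.

The conjecture in \cite{PV15} is stated in a finer form: it asks for the error $2\sqrt{n-1}/n$, for each $n$ and with $a=0$. We do not prove this. With $a=0$ our method gives $(4+o(1))/\sqrt n$; see Remark \ref{rem.open}.

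\section{Preliminaries}

Throughout, $(M,\tau)$ is a von Neumann algebra with a faithful normal tracial state, $A\subset M$ is a MASA and $\omega$ is a free ultrafilter on $\mathbb N$. We write $E$ for the trace preserving expectation onto $A$, and also for the one onto $A^\omega$.

We use two standard facts. The first is that $\sum_{p\in\cP}pyp\to E(y)$ in $\|\cdot\|_2$ along the finite partitions $\cP$ of $1$ in $A$. By iteration, any countable subset of $M$ lies in a subalgebra $M_0$ with separable predual in which $A\cap M_0$ is a MASA, with expectation $E|_{M_0}$. The second is that $A^\omega\subset M^\omega$ is a countably saturated MASA inclusion. Thus, if conditions on a bounded tuple, expressed through $\tau$, $E$ and continuous functional calculus, can be met up to arbitrarily small errors, then they can be met exactly.

For the rest of this section $M$ has separable predual. Write $A=L^\infty(X,\mu)$, and fix increasing finite partitions $\cP_k$ that separate the points of $X$. A partial isometry $v\in M$ is {\it normalizing} if $v^*v,vv^*\in A$ and $vAv^*=Avv^*$. These generate a von Neumann algebra $N$ in which $A$ is a Cartan subalgebra. By \cite{FM77}, the elements of $N$ are represented by matrices on a countable measure preserving equivalence relation $\cR$ on $X$.

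For $y\in M$, we denote by $y(s,t)$, $(s,t)\in\cR$, the matrix of $E_N(y)$. Then $y(s,s)=E(y)(s)$ and $y^*(s,t)=\overline{y(t,s)}$. If a normalizing $v$ carries $t$ to $s$, then $|y(s,t)|=|E(yv^*)(s)|$. For $y,z\in N$ and $\xi\in A$, we have $E(y\xi z)(s)=\sum_t y(s,t)z(t,s)\xi(t)$. The Cauchy--Schwarz and Bessel inequalities give, for $y,z\in M$ and $f\in A_+$,
\begin{equation}\label{eq.cs}
|(yz)(s,t)|^2\le E(yy^*)(s)\,E(z^*z)(t),\qquad \sum_t f(t)|y(s,t)|^2\le E(yfy^*)(s).
\end{equation}

The following lemma is a form of Popa's intertwining argument for MASAs \cite[Appendix]{P06}.

\begin{lemma}\label{lem.diffuse}
If $y,z\in M$ and $E_N(y)=0$, then $\sum_{p\in\cP_k}\|E(ypz)\|_2^2\to0$.
\end{lemma}
\begin{proof}
In the basic construction $\langle M,e_A\rangle$, the sum equals $\Tr(y^*e_Ay\,T_k)$, where $T_k=\sum_{p\in\cP_k}p\,ze_Az^*p$. The $T_k$ converge in $L^2(\Tr)$ to a positive element $T\in A'\cap\langle M,e_A\rangle$ of finite trace. Since $e_Aye_N=0$, it suffices to show that $T=e_NT$. For this it is enough that every nonzero $A$-subbimodule of $L^2(M)$ of finite right dimension meets $L^2(N)$ nontrivially.

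Diagonalizing the left action in such a bimodule, we find a projection $q\in A$, a vector $\xi=\xi q\ne0$ and a homomorphism $\theta:A\to Aq$ with $a\xi=\xi\theta(a)$. Write $\xi=v|\xi|$ and $P=\theta(A)'\cap qMq$. Then $|\xi|$ is affiliated with $P$ and $vPv^*\subset A$, so $v^*v$ is an abelian projection of $P$. Its central support $q_0$ belongs to $A$, and $Pq_0$ is finite of type I. The MASA $Aq_0$ of $Pq_0$ is conjugate to the diagonal one \cite{K84}. Hence $Pq_0\subset N$, and there is $v_1\in Pq_0$ with $v_1v_1^*=v^*v$ and $v_1^*v_1\in A$. Now $vv_1$ is normalizing, so $\xi=(vv_1)v_1^*|\xi|\in L^2(N)$.
\end{proof}

For $y,z\in M$, define $\Phi_{y,z}\in\cB(L^2(A))$ by $\Phi_{y,z}(\xi)=E(y\xi z)$. Let $\cC$ be the C$^*$-algebra generated by these operators. It contains $A$ and is stable under complex conjugation.

\begin{proposition}\label{prop.pi}
There is a unital $*$-homomorphism $\pi:\cC\to L(\cR)$ such that $\pi(\Phi_{y,z})$ has matrix $y(s,t)z(t,s)$.
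\end{proposition}
\begin{proof}
Consider the state $\varphi(T)=\lim_{k\to\omega}\sum_{p\in\cP_k}\langle Tp,p\rangle$ on $\cC$, with GNS representation $\pi$ and cyclic vector $\Omega$. Put $k_{y,z}(s,t)=y(s,t)z(t,s)$, so that $\sum_t|k_{y,z}(s,t)|\le\|y\|\,\|z\|$. By Lemma \ref{lem.diffuse}, the vector $\pi(\Phi_{y,z})\Omega$ is unchanged when $y,z$ are replaced by $E_N(y),E_N(z)$. For elements of $N$, dominated convergence gives
$$\varphi(\Phi_{y',z'}^*\Phi_{y,z})=\int\sum_t k_{y,z}(s,t)\overline{k_{y',z'}(s,t)}\,d\mu(s).$$
Thus $\pi(\Phi_{y,z})\Omega\mapsto k_{y,z}$ identifies the closed span of these vectors with $L^2(\cR)$. The kernels $k_{fv,v^*}$, with $f\in A$ and $v$ normalizing, are already total. Since $\Phi_{y,z}\Phi_{fv,v^*}=\Phi_{yfv,v^*z}$, the operator $\pi(\Phi_{y,z})$ acts on them by left convolution with $k_{y,z}$. As $\Phi_{y,z}^*=\Phi_{y^*,z^*}$, it follows that $L^2(\cR)$ is the whole GNS space. Finally, $\pi(\Phi_{y,z})$ commutes with right convolutions, so it belongs to $L(\cR)$.
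\end{proof}

For a matrix $T$ over $\cC$, we write $\Tr T$ for the sum of the traces of the diagonal entries of $\pi(T)$. We use the same symbol for matrices over $L(\cR)$. Note that $\pi$ preserves operator inequalities and that $\Tr\Phi_{y,z}=\tau(E(y)E(z))$.

\begin{lemma}\label{lem.flat}
Let $A_1\subset M_1$ be a MASA in a tracial extension of $M$ with separable predual, such that $A\subset A_1$ and $E_{A_1}|_M=E$. If the matrix coefficients of $y\in M$ are bounded by $\theta$, then so are its matrix coefficients relative to $A_1\subset M_1$.
\end{lemma}
\begin{proof}
Put $m_k=\max_{p\in\cP_k}E(ypy^*)\in A$. Applying Lemma \ref{lem.diffuse} to $y-E_N(y)$, we see that $m_k(s)\to\max_t|y(s,t)|^2$ in measure. By \eqref{eq.cs}, applied in $M_1$, each $m_k$ dominates the squared moduli of the new coefficients.
\end{proof}

\section{Optimal partial pavings}

This section is devoted to the paving of elements without large matrix coefficients. That restriction will be removed in Section 4.

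\begin{proposition}\label{prop.main}
There is an absolute constant $n_0$ with the following property. Let $n\ge n_0$, let $M$ have separable predual, and let $x=x^*\in M$ satisfy
$$E(x)=0,\qquad E(x^2)\le1,\qquad \|x\|\le2n^{1/8},\qquad |x(s,t)|\le n^{-1/8}.$$
Then there exist a partition of $1$ with projections $p_1,\dots,p_n\in A^\omega$ and $a=a^*\in A^\omega$ such that
$$\Bigl\|\sum_{c=1}^np_cxp_c-a\Bigr\|\le(2+13n^{-1/100})\,n^{-1/2}.$$
\end{proposition}

We fix the constants
$$\eta=n^{-1/100},\qquad \lambda=(2+10\eta)n^{-1/2},\qquad \lambda'=\frac{\lambda}{1-\eta},\qquad b=2n^{1/8},$$
$$\nu=1-\frac1{\log n},\qquad L=\eta^{-6},\qquad d_0=\eta^7n^{1/2},\qquad d_1=2+(3\eta^{-2})^{\log n}.$$
The integer $n$ is assumed large. In particular, $\eta\le1-\nu\le1/2$ and $\lambda'\le(2+13\eta)n^{-1/2}$. Implied constants are absolute, while $C_n$ denotes constants depending only on $n$. We also fix $0<\delta<1$, which will tend to $0$, and put $\gamma=\sqrt\delta/20$ and $K=(2\eta)^{-1}\log(1/\delta)$. Elements of $A^\omega$ are viewed as functions on a probability space, and null sets are ignored.

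\subsection*{The variational problem}

\begin{definition}
A {\it configuration} consists of the following data.

$1^\circ$ For each colour $c\in\{1,\dots,n\}$ and each sign $m=\pm1$, self-adjoint elements $D_{c,m}\in A^\omega$ and $y_{c,m}\in M^\omega$ such that
$$-b/2\le D_{c,m}\le d_1,\qquad 0\le y_{c,m}\le b+mx,\qquad H_{c,m}:=D_{c,m}-mx+y_{c,m}\ge\gamma.$$
We put $D_c=D_{c,+}+D_{c,-}$.

$2^\circ$ A measurable labelling of the points. A point is either {\it painted} with one colour $c$, which requires $D_c\le2\lambda'$, or {\it open}. An open point carries a list $J$ of colours, with $D_c\ge2\lambda$ for $c\in J$, and is of {\it type} I or {\it type} II.

$3^\circ$ A function $d\in A^\omega$ with $d_0/2\le d\le d_1$ and, at each point of type I, a sublist $J_0\subset J$ such that $|J\setminus J_0|\le1$ and $D_{c,+}=D_{c,-}=d$ for $c\in J_0$. At points of type II we put $J_0=\emptyset$.
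\end{definition}

Let $e$ be the projection of the open points, and $e_c\le e$ that of the points where $c\in J$. Dropping the indices $c,m$ when no confusion can arise, we put
$$G=H^{-1},\quad g=E(G),\quad h=g^{-1},\quad \rho=h^{1/2}Gh^{1/2},\quad \rho^\circ=\rho-1,\quad S=E(H)-h.$$
Then $E(\rho^\circ)=0$ and
\begin{equation}\label{eq.S}
\rho^\circ\rho^{-1}\rho^\circ=\rho-2+\rho^{-1},\qquad E(\rho^\circ\rho^{-1}\rho^\circ)=gS.
\end{equation}
In particular $S\ge0$. On $e_c$, we define $w_c=(h_{c,+}+h_{c,-})^{-1}$ and the {\it capacity}
\begin{equation}\label{eq.cap}
\sigma_c=1-(D_c-2\lambda)w_c=w_c\Bigl(2\lambda+\sum_m\bigl(E(y_{c,m})-S_{c,m}\bigr)\Bigr)\le1.
\end{equation}
We subtract two penalties from the total capacity. The first is $\psi_c=\eta(\lambda/D_c)^\nu$, which will make the second variation strictly favourable. The second is $\chi=Ld_0/d$ at points of type I and $\chi=L$ at points of type II, which will force open points to have long lists. The quantity to be maximized is
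$$\Psi=-\tau\bigl(e\exp(K(1-F))\bigr)-\sum_{c,m}\tau(\delta G_{c,m}+y_{c,m}),\quad\text{where}\quad F=\sum_{c\in J}(\sigma_c-\psi_c)-\chi.$$

\begin{lemma}\label{lem.max}
There is a configuration maximizing $\Psi$ with the following properties.

$(a)$ $\Psi\ge-5\sqrt n\,\delta$.

$(b)$ At open points, $D_c>2\lambda'$ and $\sigma_c\ge\psi_c$ for all $c\in J$. At points of type {\rm I}, $d\ge d_0$, and $|J\setminus J_0|=1$ unless $J$ is empty.

$(c)$ $H_{c,m}\ge2\gamma$ for all $c,m$.
\end{lemma}
\begin{proof}
Consider the configuration in which all points are of type I, $J=J_0$ contains all colours, $y_{c,m}=0$ and $D_{c,m}=d=\sqrt n$. From
$$G=d^{-1}+d^{-2}mx+d^{-3}x(1-mx/d)^{-1}x$$
we get $S\le d^{-1}(1-b/d)^{-1}\le(1+\eta)n^{-1/2}$. Since $w_c\ge1/(2d)$, formula \eqref{eq.cap} gives $n\sigma_c\ge1+9\eta$. Also $n\psi_c\le n\eta(2/n)^\nu\le6\eta$ and $\chi=\eta$. So $F\ge1+2\eta$ and $\Psi\ge-5\sqrt n\,\delta$. By saturation, the supremum of $\Psi$ is attained, and $(a)$ follows.

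The first three assertions in $(b)$ hold at any maximizer. Otherwise, we would increase $\Psi$ by painting a point, by deleting a colour from a list, or by changing type I to type II. The last one is arranged by moving a colour from $J_0$ to $J\setminus J_0$, which does not affect $\Psi$.

For $(c)$, fix $c,m$. Let $q$ be the spectral projection of $H$ for $[\gamma,2\gamma]$, and put $Z=b+mx-y=D+b-H$. Then $0\le Z\le2b$ and $qZq\ge(b/4)q$. For small $r>0$, we may replace $y$ by $y+rZqZ$. This decreases $G$ and $w_c$, so it does not decrease $F$. The right derivative of $\Psi$ is therefore at least
$$\delta\tau(G^2ZqZ)-\tau(ZqZ)\ge\Bigl(\frac{\delta}{4\gamma^2}\cdot\frac{b^2}{16}-4b^2\Bigr)\tau(q)\ge2b^2\tau(q).$$
Hence $q=0$.
\end{proof}

We fix such a configuration. Call an open point {\it good} if $F\ge1$ and $E(y_{c,m})\le\eta\lambda/4$ for all $c,m$. By $(a)$, the open points that are not good have measure at most $C_n\delta$. Put $\beta_c=(w_cD_c)^{-1}$.

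\begin{lemma}\label{lem.good}
At a good point, for every $c\in J$,
\begin{gather}
S_{c,+}+S_{c,-}\le3\lambda,\qquad 0<\sigma_c\le3\lambda w_c,\qquad 1-\sigma_c\ge\eta/2,\label{eq.g1}\\
\eta\le\beta_c\le1+\eta/4,\qquad \psi_c\ge\eta\beta_c\lambda w_c,\qquad -1\le D_{c,m}\le d_1-1.\label{eq.g2}
\end{gather}
At a good point of type {\rm II}, $|J|\ge L$. At a good point of type {\rm I}, $|J_0|\ge\eta n/6$ and $h_{c,m}=d+O(\lambda)$ for $c\in J_0$.
\end{lemma}
\begin{proof}
The first two estimates follow from \eqref{eq.cap} and $\sigma_c\ge\psi_c>0$. Since $h=D+E(y)-S$ and $D_c>2\lambda$, we have $\beta_c\le1+\eta/4$. Since $D_c>2\lambda'$, we have
$$1\ge1-\sigma_c\ge\eta D_cw_c=\eta/\beta_c.$$
This gives the lower bounds on $\beta_c$ and $1-\sigma_c$. Next, $\psi_c\ge\eta\lambda/D_c=\eta\beta_c\lambda w_c$. From $\psi_c\le\sigma_c\le3\lambda/(\eta D_c)$ we get $(D_c/\lambda)^{1-\nu}\le3\eta^{-2}$, so $D_c\le d_1-2$. Together with $D_{c,m}\ge-E(y_{c,m})\ge-1$, this proves \eqref{eq.g2}.

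Each colour contributes less than $1$ to $F$, and $F\ge1$. At type II this gives $|J|\ge L$. At type I it gives $\sum_{c\in J_0}\sigma_c\ge\chi=\eta\sqrt n/d$. For $c\in J_0$ we have $h_{c,m}=d+O(\lambda)$, and hence $\sigma_c\le2\lambda/d$. So $|J_0|\ge\eta n/6$.
\end{proof}

We now pass to a subalgebra $M_1\subset M^\omega$ with separable predual that contains $M$ and the configuration, and in which $A_1=A^\omega\cap M_1$ is a MASA. The notation of Section 2 will refer to $A_1\subset M_1$. By Lemma \ref{lem.flat}, we still have $|x(s,t)|\le n^{-1/8}$.

\subsection*{First and second variation}

Let $q_0$ be the projection of the good points of type I. For $c\ge1$, let $q_c$ be the projection of the good points where $c\in J\setminus J_0$, and put $J_c=\{c\}$. Set
$$\ell_0=\tau(q_0),\qquad \ell_1=\sum_{c\ge1}\tau(q_c).$$
Then $\ell_0\le\ell_1$, and the good points have measure at most $\ell_0+\ell_1/L$.

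A {\it direction} is a family $\xi=(\xi_0,\dots,\xi_n)$ of real functions $\xi_j\in A_1q_j$. On $q_0$, for $c\in J_0$, put
$$\kappa_{c,m}=d\,g_{c,m}=1+O(\lambda/d),\qquad\text{where}\quad\lambda/d\le\lambda/d_0=O(\eta^{93}).$$
Define $\theta_{c,m}=\xi_c+1_{\{c\in J_0\}}\kappa_{c,m}\xi_0$. We replace $D_{c,m}$ by $D_{c,m}-r\theta_{c,m}h_{c,m}$ and $d$ by $d(1-r\xi_0)$, leaving the other data fixed. By Lemmas \ref{lem.max} and \ref{lem.good}, this is a configuration for all small real $r$.

Put $\alpha_{c,m}=w_ch_{c,m}$, so that $\alpha_{c,+}+\alpha_{c,-}=1$. A bar will denote the average over $m$ with these weights. Put also
$$k=E(\rho^\circ\theta\rho^\circ),\qquad P=E(\rho^\circ\theta\rho\,\theta\rho^\circ).$$
The perturbed resolvent is $G(r)=g^{1/2}(\rho^{-1}-r\theta)^{-1}g^{1/2}$, so
$$g(r)=g\bigl(1+r(\theta+k)+r^2(\theta^2+2\theta k+P)\bigr)+o(r^2).$$
By Cauchy--Schwarz, $w_c(r)\le\sum_m\alpha_{c,m}^2g_{c,m}(r)$, with equality at $r=0$. Moreover, $\alpha^2g=w_c\alpha$ and $(D_c(r)-2\lambda)w_c=1-\sigma_c-r\bar\theta$. Hence
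\begin{multline}\label{eq.exp}
\sigma_c(r)\ge\sigma_c+r\bigl(\sigma_c\bar\theta-(1-\sigma_c)\bar k\bigr)\\
+r^2\Bigl(\bar\theta^{\,2}-(1-\sigma_c)\overline{\theta^2}-\overline{(2(1-\sigma_c)\theta-\bar\theta)k}-(1-\sigma_c)\bar P\Bigr)+o(r^2).
\end{multline}
The penalties become $\psi_c(1-r\beta_c\bar\theta)^{-\nu}$ and $\chi(1-r\xi_0)^{-1}$. Note that $\beta_c\bar\kappa=1$ for $c\in J_0$.

Let $f=Ke\exp(K(1-F))$, and define the positive elements
$$\Pi_{c,m}=\rho^\circ e_cf(1-\sigma_c)\alpha_{c,m}\rho^\circ+\delta\rho g\rho,\qquad I_{c,m}=E(\Pi_{c,m}).$$
Inserting \eqref{eq.exp} into $\Psi$ gives a minorant with a local maximum at $r=0$. Its first derivative vanishes in every direction, which means that
\begin{align}
I_{c,+}+I_{c,-}&=f(\sigma_c-\nu\beta_c\psi_c)&&\text{on }q_c,\label{eq.st1}\\
\sum_{c\in J_0}\sum_m\kappa_{c,m}I_{c,m}&=f\Bigl(\sum_{c\in J_0}(\sigma_c\bar\kappa-\nu\psi_c)-\chi\Bigr)&&\text{on }q_0.\label{eq.st0}
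\end{align}
Its second order coefficient is nonpositive, which means that
\begin{equation}\label{eq.second}
Q(\xi):=\cV(\xi)-\cX(\xi,\xi)-\cB(\xi)\le\frac K2\tau\bigl(f\dot F(\xi)^2\bigr).
\end{equation}
Here $\dot F(\xi)\in A_1e$ is the first order change of $F$, and
\begin{align*}
\cB(\xi)&=\sum_{c,m}\tau(\Pi_{c,m}\theta_{c,m}\rho_{c,m}\theta_{c,m}),\\
\cX(\xi',\xi)&=\sum_c\tau\Bigl(e_cf\,\overline{(2(1-\sigma_c)\theta'-\bar\theta')k}\Bigr),
\end{align*}
where $\theta'$ comes from $\xi'$ and $k$ from $\xi$. Finally, $\cV(\xi)=\sum_j\tau(V_j\xi_j^2)$, with
\begin{align*}
V_c&=f\bigl(\sigma_c-\tfrac12\nu(\nu+1)\beta_c^2\psi_c\bigr)\qquad(c\ge1),\\
V_0&=f\Bigl(\sum_{c\in J_0}\bigl(\bar\kappa^2-(1-\sigma_c)\overline{\kappa^2}-\tfrac12\nu(\nu+1)\psi_c\bigr)-\chi\Bigr).
\end{align*}

We give the directions the Hilbert norm
$$\|\xi\|^2=\sum_j\tau(W_j\xi_j^2),\qquad W_j=f\lambda\sum_{c\in J_j}w_c.$$
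Each $W_j$ is invertible in $A_1q_j$. By \eqref{eq.g1}, \eqref{eq.st1} and \eqref{eq.st0},
\begin{equation}\label{eq.I}
\sum_{c\in J_j}\sum_mI_{c,m}\le4W_j\qquad\text{on }q_j.
\end{equation}
In the coordinates $W_j^{1/2}\xi_j$, each quadratic form above is given by a real symmetric matrix over $\cC$. We identify the form with this matrix. Inequalities between forms then pass through $\pi$, and their traces are defined.

The map $\xi\mapsto\dot F(\xi)$ is a row over $\cC$ with left support under $e$. Since $L(\cR)$ is finite, the right support of its image under $\pi$ has trace at most $\tau(e)$. So \eqref{eq.second} has the following consequence for projections $\mathsf p$ in the matrix algebra over $L(\cR)$:
\begin{equation}\label{eq.count}
\text{if }\ \mathsf p\,\pi(Q)\,\mathsf p\ge\eps\mathsf p\ \text{ for some }\eps>0,\ \text{ then }\ \Tr\mathsf p\le\tau(e).
\end{equation}

\subsection*{Counting the improving directions}

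Write $\xi=\xi^0+\xi^1$, where $\xi^0=(\xi_0,0,\dots,0)$. We first examine $Q$ on the directions $\xi^1$.

\begin{lemma}\label{lem.single}
The restriction of $Q$ to the directions with $\xi_0=0$ is at most $2/\eta$ and has trace at least $\eta^4\ell_1/8$.
\end{lemma}
\begin{proof}
In these directions $\theta_{c,m}=\xi_c$. Writing $k=E((\rho^\circ\theta\rho^{1/2})(\rho^{-1/2}\rho^\circ))$ and using \eqref{eq.S}, we get $k^2\le gSP$. Therefore $\bar k^2\le w_c(S_{c,+}+S_{c,-})\bar P\le3\lambda w_c\bar P$ on $q_c$. By \eqref{eq.g1},
\begin{align*}
Q(\xi)&\le\sum_c\tau\Bigl(q_cf\bigl(\sigma_c\xi_c^2+|\xi_c\bar k|-(1-\sigma_c)\bar P\bigr)\Bigr)\\
&\le\sum_c\tau\Bigl(f\Bigl(\sigma_c+\frac{3\lambda w_c}{4(1-\sigma_c)}\Bigr)\xi_c^2\Bigr)\le\frac2\eta\|\xi\|^2.
\end{align*}
The matrix of $\cX$ vanishes on the diagonal of $\cR$, because $E(\rho^\circ)=0$. The diagonal of $\cB$ is $I_{c,+}+I_{c,-}$, because $E(\rho)=1$. By \eqref{eq.st1} and \eqref{eq.g2}, the diagonal of $Q$, before normalization by $W_c$, is thus
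$$V_c-I_{c,+}-I_{c,-}=f\nu\beta_c\psi_c\Bigl(1-\frac{1+\nu}2\beta_c\Bigr)\ge\frac{\eta^4}8W_c.\qedhere$$
\end{proof}

The next lemma shows that the directions $\xi^0$ are all improving, and do not interact with the others, up to an error of small trace.

\begin{lemma}\label{lem.split}
There are quadratic forms $Q_1$ and $\cS\ge0$, given by matrices over $\cC$, such that
$$Q(\xi)\ge Q_1(\xi^1)+\frac{\eta^4}{20}\|\xi^0\|^2-\cS(\xi),$$
$$Q_1\le2/\eta,\qquad \Tr Q_1\ge\eta^4\ell_1/10,\qquad \Tr\cS=O(\eta^{12})\,\ell_1.$$
\end{lemma}
\begin{proof}
{\it The form $\cB$.} Since $H\le D+b$, we have $\rho=u+R$, where $u=h(D+b)^{-1}\in A_1$, $0\le u\le1$ and $R\ge0$. Replacing the factor $\rho$ in the formula for $\cB$ by $u$ and by $R$, we split $\cB=\cB_u+\cB_R$ into positive forms. The form $\cB_u$ is diagonal. By Cauchy--Schwarz for $\cB_R$,
\begin{equation}\label{eq.B}
\cB(\xi)\le\cB(\xi^1)+\eta^5\cB_R(\xi^1)+\cB_u(\xi^0)+(1+\eta^{-5})\cB_R(\xi^0).
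\end{equation}
By \eqref{eq.I}, the trace of $\cB_R(\xi^1)$ is at most $4\ell_1$. On $q_0$, for $c\in J_0$, we have $E(R)=1-u=O(b/d_0)=O(\eta^{30})$. So the trace of $\cB_R(\xi^0)$ is $O(\eta^{30})\ell_0$.

{\it The diagonal terms.} For $c\in J_0$, the quantities $\lambda/d$ and $\lambda w_c$ are comparable, and $\overline{\kappa^2}-\bar\kappa^2=O((\lambda/d)^2)$. Thus
$$\bar\kappa^2-(1-\sigma_c)\overline{\kappa^2}=\sigma_c\bar\kappa+O(\eta^{93})\lambda w_c.$$
Using \eqref{eq.st0}, \eqref{eq.I} and $\beta_c=1/\bar\kappa\ge1/2$, we obtain
$$V_0-\sum_{c\in J_0}\sum_m\kappa_{c,m}^2I_{c,m}\ge\frac{\nu(1-\nu)}2f\sum_{c\in J_0}\psi_c-O(\eta^{93})W_0\ge\frac{\eta^2}{10}W_0.$$
Consequently,
\begin{equation}\label{eq.V}
\cV(\xi^0)-\cB_u(\xi^0)\ge\frac{\eta^2}{10}\|\xi^0\|^2.
\end{equation}

{\it The form $\cX$.} Write $\cX(\xi',\xi)=\sum_{j,l}\tau(\xi_j'\,T_{jl}\xi_l)$, with $T_{jl}\in q_j\cC q_l$. By Proposition \ref{prop.pi}, the matrix of $\pi(T_{jl})$ satisfies
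$$|T_{jl}(s,t)|\le8f(s)\sum_{c\in J_j(s)\cap J_l(t)}\ \sum_m\alpha_{c,m}(s)|\rho^\circ_{c,m}(s,t)|^2.$$
Since $1-\sigma_c\ge\eta/2$ at good points, the definition of $\Pi$, together with \eqref{eq.cs} and \eqref{eq.I}, gives
\begin{equation}\label{eq.col}
\sum_{j,s}|T_{jl}(s,t)|=O(\eta^{-1})\,W_l(t).
\end{equation}
We claim that also
\begin{equation}\label{eq.sup}
|T_{jl}(s,t)|=O(\eta^{18})\,W_j(s)\qquad\text{if } j=0\text{ or }l=0.
\end{equation}

Let $s\ne t$ be good points having $c$ in both lists. Applying \eqref{eq.cs} to $y=y^{1/2}y^{1/2}$ gives $|y(s,t)|\le\lambda$. Applying it to the positive element in \eqref{eq.S}, and using $\rho^{-1}=g^{1/2}Hg^{1/2}$, we get
$$|\rho^\circ(s,t)|\le\sqrt{g(s)g(t)}\,\Bigl(|H(s,t)|+\sqrt{S(s)S(t)}\Bigr)\le2n^{-1/8}\sqrt{g(s)g(t)}.$$
If $l=0$, then $g(t)\le2/d_0$. As $\alpha g=w_c$, the ratio $|T_{j0}(s,t)|/W_j(s)$ is $O(n^{-1/4}/(\lambda d_0))=O(\eta^{18})$. If $j=0$ and $l\ne0$, only the colour $c=l$ contributes. The factorization $\rho^\circ=(\rho^\circ\rho^{-1/2})\rho^{1/2}$ gives $|\rho^\circ(s,t)|^2\le g(s)S(s)\le3\lambda g(s)$. The ratio is then $O(1/|J_0(s)|)=O(\eta^{99})$. This proves \eqref{eq.sup}.

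Let $T$ be the matrix with entries $W_j^{-1/2}T_{jl}W_l^{-1/2}$ when $j=0$ or $l=0$, and $0$ otherwise. Multiplying \eqref{eq.col} by \eqref{eq.sup} and integrating in $t$, we find $\Tr(T^*T)=O(\eta^{17})\ell_1$. Moreover,
\begin{equation}\label{eq.X}
|\cX(\xi,\xi)-\cX(\xi^1,\xi^1)|\le\eta^5\|\xi\|^2+\eta^{-5}\|TW^{1/2}\xi\|_2^2.
\end{equation}
Now put
\begin{align*}
Q_1(\xi^1)&=Q(\xi^1)-\eta^5\cB_R(\xi^1)-\eta^5\|\xi^1\|^2,\\
\cS(\xi)&=(1+\eta^{-5})\cB_R(\xi^0)+\eta^{-5}\|TW^{1/2}\xi\|_2^2.
\end{align*}
The assertions follow from \eqref{eq.B}, \eqref{eq.V}, \eqref{eq.X} and Lemma \ref{lem.single}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.main}]
By Lemma \ref{lem.split}, the spectral projection of $\pi(Q_1)$ for $[\eta^4/20,\infty)$ has trace at least $\eta^5\ell_1/40$. Add to it the projection $q_0$ in the coordinate $0$, and intersect with the spectral projection of $\pi(\cS)$ for $[0,\eta^4/40]$. The intersection lowers the trace by $O(\eta^8)\ell_1$. We obtain a projection $\mathsf p$ with
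$$\mathsf p\,\pi(Q)\,\mathsf p\ge\frac{\eta^4}{40}\mathsf p\qquad\text{and}\qquad\Tr\mathsf p\ge\ell_0+\frac{\eta^5}{50}\ell_1.$$
By \eqref{eq.count},
$$\ell_0+\frac{\eta^5}{50}\ell_1\le\tau(e)\le\ell_0+\eta^6\ell_1+C_n\delta.$$
Therefore $\ell_0\le\ell_1\le C_n\delta$, and so $\tau(e)\le C_n\delta$.

Let $p_c$ be the projection of the points painted with $c$, and put
$$a=\frac12\sum_cp_c(D_{c,+}-D_{c,-}),\qquad y_m=\sum_cp_cy_{c,m}p_c.$$
Since $H_{c,m}\ge0$ and $p_cD_c\le2\lambda'p_c$, we have
$$m\Bigl(\sum_cp_cxp_c-a\Bigr)\le\lambda'+y_m\qquad(m=\pm1).$$
Here $\|a\|\le b$ and $0\le y_m\le2b$, while $\tau(y_m)$ and $\tau(1-\sum_cp_c)$ are at most $C_n\delta$. As $\delta$ is arbitrary, saturation yields the same inequalities with $y_m=0$ and $\sum_cp_c=1$.
\end{proof}

\section{Applications to the paving size}

\begin{theorem}\label{thm.var}
Let $A$ be a MASA in a tracial von Neumann algebra $M$, and let $n\ge n_0$. Suppose that $x=x^*\in M\ominus A$ satisfies $E(x^2)\le1$ and $\|x\|\le n^{1/8}$. Then there exist a partition of $1$ with projections $p_1,\dots,p_n\in A^\omega$ and $a=a^*\in A^\omega$ such that
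$$\Bigl\|\sum_{c=1}^np_cxp_c-a\Bigr\|\le\eps_n:=\frac{2+13n^{-1/100}}{\sqrt n}\qquad\text{and}\qquad\|a\|\le\eps_n.$$
\end{theorem}
\begin{proof}
We may assume that $M$ has separable predual. Consider the graph
$$\mathcal G=\{(s,t)\in\cR\mid|x(s,t)|>n^{-1/8}\}.$$
It is symmetric and has no loops. By \eqref{eq.cs}, its degrees are at most $n^{1/4}$. So it is a finite disjoint union of graphs of normalizing partial isometries $v_i$.

Let $z=z^*\in\sum_iAv_i$ have matrix $x(s,t)(1-3n^{-1/2}/|x(s,t)|)$ on $\mathcal G$. By the Schur test, $\|z\|\le n^{1/8}$. The element $\tilde x=x-z$ has coefficients of modulus $3n^{-1/2}$ on $\mathcal G$, and $E(\tilde x^2)\le E(x^2)$. Proposition \ref{prop.main} thus gives $p_c$ and $a$ with $\|\sum_cp_c\tilde xp_c-a\|\le\eps_n<3n^{-1/2}$.

For each $i$, the element $r_i=\sum_cp_cv_ip_cv_i^*$ is a projection in $A^\omega v_iv_i^*$, and
$$\Bigl|E\Bigl(\bigl(\textstyle\sum_cp_c\tilde xp_c-a\bigr)v_i^*\Bigr)\Bigr|=|E(\tilde xv_i^*)|\,r_i=3n^{-1/2}r_i.$$
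This forces $r_i=0$, that is, $p_cv_ip_c=0$ for all $c$. Hence $\sum_cp_c\tilde xp_c=\sum_cp_cxp_c$. Applying $E$ to the paving inequality gives $\|a\|\le\eps_n$.
\end{proof}

By scaling, the paving error of a fixed nonzero $x=x^*\in M\ominus A$ is at most $(2+o(1))\|E(x^2)\|^{1/2}/\sqrt n$. The norm of $x$ does not enter the leading term.

\begin{theorem}\label{thm.size}
Let $A_k\subset M_k$ be any sequence of MASAs in tracial von Neumann algebras, and put $\bM=\prod_\omega M_k$ and $\bA=\prod_\omega A_k$. For all $\eps>0$ below an absolute constant,
$$\nn(\bA\subset\bM;\eps)\le\bigl\lceil(2+13\eps^{1/50})^2\,\eps^{-2}\bigr\rceil.$$
The same bound holds for $\nn(\cD\subset\cB(\ell^2\mathbb N);\eps)$.
\end{theorem}
\begin{proof}
Let $n$ be the right hand side, so that $\eps_n\le\eps$. Lift a self-adjoint contraction $x\in\bM\ominus\bA$ to self-adjoint contractions $x_k\in M_k$. The elements $x_k'=x_k-E(x_k)$ also represent $x$, and satisfy $\|x_k'\|\le2$ and $E(x_k'^2)\le1$. Apply Theorem \ref{thm.var} to $x_k'$ and choose representatives. This gives a partition $(p_{c,k})_c$ in $A_k$ and a self-adjoint contraction $a_k\in A_k$ such that
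$$\tau\Bigl(\bigl(\bigl|\textstyle\sum_cp_{c,k}x_k'p_{c,k}-a_k\bigr|-\eps\bigr)_+\Bigr)<1/k.$$
These sequences define the required paving of $x$.

When $M$ is a matrix algebra, $M^\omega=M$. So Theorem \ref{thm.var} paves every finite corner of a self-adjoint contraction in $\cB(\ell^2\mathbb N)\ominus\cD$ with $n$ projections and error $\eps$. Along a subsequence, the colourings and the diagonal operators $a$ converge pointwise. Their limits pave the whole operator.
\end{proof}

The leading term cannot be improved. The following lower bound is a standard random matrix argument, arranged to allow for the element $a$.

\begin{proposition}\label{prop.lower}
Let $n\ge2$ and $\delta>0$. There is a finite self-adjoint matrix $x$, with zero diagonal and $\|x\|\le1$, such that
$$\Bigl\|\sum_{c=1}^np_cxp_c-a\Bigr\|\ge\frac{2\sqrt{n-1}}n-\delta$$
for every diagonal partition $p_1,\dots,p_n$ and every diagonal matrix $a$.
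\end{proposition}
\begin{proof}
Let $k$ be a large multiple of $2n$, and let $v\in M_k(\mathbb C)$ be a Haar distributed self-adjoint unitary of trace zero. For a diagonal projection $p$ of trace $1/n$, the expected moments of $pvp$ converge to those of the free model \cite{Vo91}. That model has norm $t_n=2\sqrt{n-1}/n$ (see \cite[Proposition 2.2]{PV15}). We may assume $\delta<t_n$. Choose an even $q$ such that, for some $\delta'>0$ and all large $k$,
$$\mathbb E\,\tau((pvp)^q)\ge(t_n-\delta/4)^q+\delta'.$$
Since $v$ and $-v$ have the same law, convexity gives the same lower bound for $\mathbb E\,\tau((p(v-a)p)^q)$, for every real diagonal $a$.

For $\|a\|\le2$, this trace is a Lipschitz function of $v$ in the unnormalized Hilbert--Schmidt norm, with constant $O_q(k^{-1/2})$. By concentration \cite[Section 4.4]{AGZ10}, the probability that $\|p(v-a)p\|<t_n-\delta/4$ is at most $2\exp(-c_0k^2)$, with $c_0>0$ independent of $k$, $p$ and $a$. There are only exponentially many pairs $(p,a)$ with $a$ in a $\delta/4$-net. The case $\|pa\|>2$ is trivial, and taking real parts handles complex $a$. So, with probability tending to $1$, we have $\|p(v-a)p\|\ge t_n-\delta/2$ for all such $p$ and all diagonal $a$.

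Every partition into $n$ projections has a member dominating such a $p$. Since $\|E(v)\|\to0$ in probability, we can take $x=(v-E(v))/(1+\|E(v)\|)$.
\end{proof}

\begin{corollary}
Let $A$ be a Cartan subalgebra of a {\rm II}$_1$ factor $M$. Then both $\nn(\cD\subset\cB(\ell^2\mathbb N);\eps)$ and $\nn(A^\omega\subset M^\omega;\eps)$ are at least $4\eps^{-2}-2$ for $0<\eps<1$, and
$$\lim_{\eps\to0}\eps^2\,\nn(\cD\subset\cB(\ell^2\mathbb N);\eps)=\lim_{\eps\to0}\eps^2\,\nn(A^\omega\subset M^\omega;\eps)=4.$$
\end{corollary}
\begin{proof}
For each $k$, the factor $M$ contains a unital system of $k\times k$ matrix units consisting of normalizing partial isometries. Together with $A^\omega$, they generate an algebra $M_k(\mathbb C)\otimes Z$, with $Z$ abelian, whose diagonal is $A^\omega$. Evaluation at a character of $Z$ turns a paving over $A^\omega$ of a scalar matrix into a matrix paving. So, in both cases, Proposition \ref{prop.lower} shows that the paving size $n$ satisfies $n\ge2$ and $2\sqrt{n-1}/n\le\eps$. This gives $n+2\ge n^2/(n-1)\ge4\eps^{-2}$. Theorem \ref{thm.size} provides the upper bound.
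\end{proof}

\begin{remark}\label{rem.open}
In \cite{PV15}, the quantity $\eps(A\subset M;n)$ is the worst error of an optimal $n$-paving over $A^\omega$ with $a=0$. Since $\|a\|\le\eps_n$ in Theorem \ref{thm.var}, we get
$$\eps(A\subset M;n)\le(4+o(1))/\sqrt n$$
for every MASA in a tracial von Neumann algebra. This is asymptotically twice the conjectured value. Our proof controls the sum $D_{c,+}+D_{c,-}$ but does not make its two terms equal, and we do not know whether the factor $2$ can be removed. The counting argument \eqref{eq.count} also needs an invariant measure on $\cR$. It therefore gives no information on the leading constant in type III algebras, where \cite{OA26} provides the correct order.
\end{remark}

\end{document}
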